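\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thm*}{Theorem}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\thick}{thick}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}

\title{On local derived equivalences of blocks with abelian defect groups}
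\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $p$ be odd and let $b$ and $b'$ be $p$-blocks over the Witt vectors with abelian defect groups. We prove that every stable equivalence of Morita type between $b$ and $b'$, and hence every Morita or derived equivalence, gives derived equivalences in characteristic $p$ between their Brauer correspondents in centralisers of elements of order $p$. Nothing is assumed about vertices or sources. For arbitrary defect groups we prove the same statement up to a regrading.
\end{abstract}

\section{Introduction}

Let $p$ be an odd prime, $k$ an algebraically closed field of characteristic $p$ and $\cO=W(k)$. Let $b$ be a block of $\cO G$, where $G$ is a finite group. We write $\Pic(b)$ for the group of $\cO$-linear Morita auto-equivalences of $b$, and $\cE(b)$ for the subgroup of those with endopermutation source. A \emph{Brauer element of order $p$} of $b$ is a pair $(u,c)$, where $u\in G$ has order $p$ and $c$ is a block of $kC_G(u)$ in Brauer correspondence with $b$.

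Livesey~\cite{liv} records two problems on Picard groups. The first is to bound $\Pic(b)$ in terms of the defect group. Such a bound follows from Eisele's finiteness theorem~\cite{ei} and the proof of Donovan's conjecture announced in~\cite{oai}. The second is whether $\Pic(b)=\cE(b)$. This holds for normal defect groups by~\cite{liv,lm}; see also~\cite{bkl}.

The source matters because it is the means by which an equivalence is passed to local subgroups. A Morita equivalence with endopermutation source induces Morita equivalences between the blocks of centralisers (Puig~\cite{pu99}). Splendid and basic Rickard complexes induce derived equivalences between them (Rickard~\cite{ri96}, Puig~\cite{pu99}). In the opposite direction, Rouquier~\cite{ro01} glues local derived equivalences to form stable equivalences. Recent results on local invariants of equivalences, such as~\cite{hu,li26}, still assume an endopermutation source. We show that local equivalences exist without any such assumption (see Theorem~\ref{thm:main}).

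\begin{thm*}
A stable equivalence of Morita type between blocks $b$ and $b'$ over $\cO$ induces a bijection between their conjugacy classes of Brauer elements of order $p$. Suppose $(u,c)$ corresponds to $(v,c')$.
\begin{enumerate}
\item There is a bounded complex $T$ of finitely generated projective $c'$-modules that generates $K^b(\mathrm{proj}\,c')$, has no self-extensions of odd degree and satisfies $\bigoplus_n\Hom(T,T[2n])\cong c$ as $k$-algebras.
\item If $b$ and $b'$ have abelian defect groups, then $c$ and $c'$ are derived equivalent.
\end{enumerate}
\end{thm*}

For elementary abelian defect groups, part (2) covers every non-trivial Brauer element, that is, all the local blocks that occur in an isotypy~\cite{br90}. The classification of finite simple groups is not used. We do not decide whether $\Pic(b)=\cE(b)$. Moreover, our local equivalences are defined over $k$ while the argument requires an equivalence over $\cO$, so it cannot simply be repeated to reach larger $p$-subgroups.

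The proof replaces the Brauer construction by the Tate construction, as is done in Smith theory (compare~\cite{tr}). This yields an equivalence of $2$-periodic derived categories. Rigidity turns the resulting periodic complex into a bounded one, at the cost of putting a grading on $c$. Such gradings can be non-trivial (see~\cite{ro11}), and most of the work goes into showing that this particular one can be removed.

We use the following notation. Blocks are regarded as algebras, $J(A)$ is the radical of an algebra $A$ and $\Omega_1(D)$ is the subgroup of $D$ generated by its elements of order $p$. We write $\thick(X)$ for the thick subcategory generated by $X$. For a $k$-algebra $A$ we set $\cH(A):=\prod_{n\geq0}\HH^n(A)$, viewed as a $\mathbb{Z}/2$-graded $k$-algebra. For an elementary abelian group $Q$, $S(Q)$ denotes $H^*(Q,k)$ modulo nilpotent elements, which we identify with the polynomial functions on $k\otimes Q$. We refer to~\cite{li18} for Brauer pairs, source algebras and nilpotent blocks, and to~\cite{ke01,ke06} for $A_\infty$-algebras and dg algebras.

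The periodic equivalences are constructed in \S\ref{sec:tate} and converted into bounded complexes in \S\ref{sec:rigid}. In \S\ref{sec:brauer} we study the Brauer homomorphism on Hochschild cohomology. This is applied to blocks with abelian defect groups in \S\ref{sec:abelian}, and \S\ref{sec:main} contains the proof of the main theorem.

\section{Tate constructions and periodic equivalences}\label{sec:tate}

Let $\Sigma=\langle s\rangle$ have order $p$. The Tate construction $(-)^{t\Sigma}$ is lax symmetric monoidal~\cite[Theorem I.3.1]{ns}, so $\bT:=\cO^{t\Sigma}$ is an $E_\infty$-ring. As $\cO$ is unramified, $\pi_*\bT=\hat H^{-*}(\Sigma,\cO)=k[t^{\pm1}]$ with $|t|=2$. Let $K$ denote the dg algebra $k[t^{\pm1}]$ with zero differential, and $\bS$ the sphere spectrum.

\begin{lem}\label{lem:E2}
There is an equivalence of $E_2$-rings $K\simeq\bT$ which is the identity on $\pi_0$.
\end{lem}

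\begin{proof}
By the Hopkins--Mahowald theorem (see~\cite{acb}), a $p$-complete $E_2$-ring in which $p=0$ receives an $E_2$-map from $\mathbb{F}_p$. The spherical Witt vectors $\bS_\cO$ of~\cite[\S5.2]{lu} map to $\cO$, and hence to $\bT$. Since $\bT$ is $E_\infty$, the product of these two maps is an $E_2$-map $k\simeq\bS_\cO\otimes\mathbb{F}_p\to\bT$.

Let $A$ be $K$ or $\bT$. The class $t$ gives a map $S^4\to B^2\mathrm{GL}_1(A)$. It extends over $\mathbb{HP}^\infty$, because the obstructions lie in odd homotopy groups of $A$. Looping twice gives an $E_2$-map $\bS[\Omega S^3]\to A$, and so an $E_2$-map $k\otimes\bS[\Omega S^3]\to A$. The source has homotopy ring $k[t]$, and for both choices of $A$ the map is the localisation at $t$.
\end{proof}

\begin{defi}
Two $k$-algebras $c$ and $c'$ are periodically equivalent if $c\otimes_kK$ and $c'\otimes_kK$ are Morita equivalent as dg $K$-algebras.
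\end{defi}

Let $\cS(b)$ be the stable category of those finitely generated $\cO\Sigma$-$b$-bimodules that are projective on each side. It is $\bT$-linear, with mapping spectra $\Hom_b(X,Y)^{t\Sigma}$. For $u\in G$ of order $p$, let $P_u$ be the right module $\cO G$ with $s$ acting as left multiplication by $u$. Then $\End_{\cO G}(P_u)=\cO G$, with $s$ acting by conjugation. The subalgebra $\cO C_G(u)$ has a $\Sigma$-free complement, so
\begin{align}\label{eq:end}
\End_{\cO G}(P_u)^{t\Sigma}\simeq\bT\otimes_\cO\cO C_G(u)\simeq\bT\otimes\bS[C_G(u)]
\end{align}
as $\bT$-algebras. Each block $c$ of $kC_G(u)$ therefore determines a summand $P_{u,c}$ of $P_u$, which lies in $\cS(b)$ if $(u,c)$ is a Brauer element of $b$.

If $u$ and $u'$ are not conjugate, then $\Hom_{\cO G}(P_u,P_{u'})$ is $\Sigma$-free. Together with (\ref{eq:end}), this shows that the subcategories $\thick(P_{u,c})$, for non-conjugate Brauer elements, are mutually orthogonal.

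\begin{prop}\label{prop:periodic}
Let $b'$ be a block of $\cO H$ and let $M$ be a $b$-$b'$-bimodule inducing a stable equivalence of Morita type. Then $-\otimes_bM$ maps each $\thick(P_{u,c})$ onto some $\thick(P_{v,c'})$. This defines a bijection between conjugacy classes of Brauer elements of order $p$, and corresponding blocks $c$ and $c'$ are periodically equivalent.
\end{prop}

\begin{proof}
An object of $\cS(b)$ is projective over $\cO\Sigma$, so its tensor product with a projective bimodule is projective. Hence $-\otimes_bM$ is a $\bT$-linear equivalence $\cS(b)\to\cS(b')$, and it also gives an equivalence after reduction modulo $p$. Set $X:=P_{u,c}\otimes_bM$. We regard $X$ as a lattice for $\Gamma:=\Sigma\times H$ and write $\overline{X}:=X/pX$.

The graded stable endomorphism ring of $\overline{X}$ is $c\otimes\hat H^*(\Sigma,k)$. The even cohomology of $\Gamma$ acts through $Z(c)\otimes k[t^{\pm1}]$, which is a domain modulo its nilradical. So the support variety of $\overline{X}$ is a single line.

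We identify this line using the character $\chi$ of $X$. The indecomposable $\cO\Sigma$-lattices are $\cO$, $\cO[\zeta_p]$ and $\cO\Sigma$. Hence the trace of $s$ on any lattice is $\dim\hat H^0-\dim\hat H^1$. Applying this to $\End_{\cO H}(X)$ gives
\begin{align*}
\frac{1}{|H|}\sum_{h\in H}\chi(s,h)\chi(s^{-1},h^{-1})=\dim_kc\neq0.
\end{align*}
Choose $h$ with $\chi(s,h)\neq0$ and let $v$ be its $p$-part. Then $\overline{X}$ is not projective over $\langle(s,v)\rangle$, and so not over its subgroup of order $p$. Since $\overline{X}$ is projective over $\Sigma$ and over $H$, it follows that $v$ has order $p$. The variety of $\overline{X}$ is thus the line belonging to $\langle(s,v)\rangle$.

Now $P_v$ is induced from the trivial lattice of $\langle(s,v)\rangle$. By the projection formula, $P_v/pP_v$ generates a thick tensor ideal of the stable category of $k\Gamma$. Such ideals are determined by varieties~\cite{bcr}, so this one contains $\overline{X}$. The stable category of $\cO\Gamma$-lattices is the bounded derived category modulo perfect complexes. In it, $X$ is a summand of $X/p^nX$ for large $n$, and $P_v/pP_v$ is a cone of an endomorphism of $P_v$. Therefore $X\in\thick(P_v)$.

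As $c$ is an indecomposable algebra, $X$ lies in a single factor $\thick(P_{v,c'})$. The same argument applies to the inverse equivalence, and orthogonality gives the first two claims.

The endomorphism rings of $P_{u,c}$ and $P_{v,c'}$ are now Morita equivalent over $\bT$. Lemma~\ref{lem:E2} gives a monoidal equivalence between $\bT$-modules and $K$-modules. It takes the algebra (\ref{eq:end}) to $kC_G(u)\otimes_kK$ and respects block idempotents, which proves the last claim.
\end{proof}

\section{Rigid periodic complexes}\label{sec:rigid}

Let $c$ and $c'$ be periodically equivalent finite-dimensional $k$-algebras. We identify dg modules over $c'\otimes K$ with $\mathbb{Z}/2$-graded complexes of $c'$-modules. The compact objects form the thick subcategory generated by $c'$ in the homotopy category of $\mathbb{Z}/2$-graded complexes of finitely generated projective modules. This subcategory has a generator $Y$ whose dg endomorphism algebra is quasi-isomorphic to $c\otimes K$.

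A \emph{lift} of $Y$ is a bounded complex $T$ of finitely generated projective modules that gives $Y$ when its degrees are read modulo $2$. The next lemma adapts the familiar argument that rigid modules are gradable (compare~\cite{kmv}).

\begin{lem}\label{lem:lift}
Every summand of $Y$ has a lift. Every lift $T$ of $Y$ generates $K^b(\mathrm{proj}\,c')$, has no self-extensions of odd degree and satisfies $\bigoplus_n\Hom(T,T[2n])\cong c$.
\end{lem}

\begin{proof}
Let $(P^0\oplus P^1,d)$ be a summand of $Y$. The group $\Aut(P^0)\times\Aut(P^1)$ acts on the scheme of odd endomorphisms of square zero. The tangent space at $d$ consists of the odd cycles of the endomorphism complex, and the Lie algebra maps onto the odd boundaries. There is no odd cohomology, so the orbit of $d$ is open.

The $\lambda\in k^\times$ for which $\lambda d$ lies in this orbit thus form an open subgroup, which must be all of $k^\times$. So the algebraic group $\{(g,\lambda)\mid gdg^{-1}=\lambda d\}$ maps onto $k^\times$, and it contains a cocharacter $\lambda\mapsto(\gamma(\lambda),\lambda^m)$ with $m>0$. The weight spaces of $\gamma$ satisfy $d(P^i_w)\subseteq P^{i+1}_{w+m}$. Grouping them according to the cosets of $\langle(1,m)\rangle$ in $\mathbb{Z}/2\times\mathbb{Z}$ gives a lift.

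For a lift $T$ of $Y$ we have $\Hom(Y,Y[i])=\bigoplus_{n\equiv i\,(2)}\Hom(T,T[n])$, which gives the last two properties. If a complex $U$ satisfies $\mathrm{RHom}(T,U)=0$, then its $\mathbb{Z}/2$-graded version is orthogonal to $Y$, and so $U$ is acyclic. Hence $T$ generates.
\end{proof}

Fix a lift $T$. It makes $c$ a $\mathbb{Z}$-graded algebra, with $\Hom(T,T[n])$ in degree $n$. Each $\HH^n(c)$ inherits a grading, whose degrees we call \emph{weights}.

\begin{lem}\label{lem:HH}
There is an isomorphism of $\mathbb{Z}/2$-graded $k$-algebras $\cH(c')\cong\cH(c)$ with the following property. For $\lambda\in k^\times$, let $\Phi_\lambda$ be the automorphism of $\cH(c)$ corresponding to multiplication by $\lambda^m$ on each $\HH^m(c')$. Then, for $x\in\HH^n(c)$ of weight $w$,
\begin{align*}
\Phi_\lambda(x)\in\lambda^{n+w}x+\prod_{i>n}\HH^i(c).
\end{align*}
\end{lem}

\begin{proof}
Let $(c,m_2,m_3,\dots)$ be a minimal $\mathbb{Z}$-graded $A_\infty$-model of the dg endomorphism algebra of $T$. By Morita invariance its Hochschild cohomology is $\HH^*(c')$. When we read degrees modulo $2$, its Hochschild complex becomes
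\begin{align*}
\mathcal{C}=\prod_{n\geq0}\Hom_k(c^{\otimes n},c).
\end{align*}
Each factor is finite-dimensional, so $\mathcal{C}$ is the product of the homogeneous components of the $\mathbb{Z}$-graded Hochschild complex. Hence $H(\mathcal{C})=\cH(c')$. Multiplication by $\lambda^m$ in total degree $m$ preserves the filtration of $\mathcal{C}$ by $n$, and acts as $\lambda^{n+w}$ on $n$-cochains of weight $w$.

The quasi-isomorphism with $c\otimes K$ gives a $\mathbb{Z}/2$-graded $A_\infty$-isomorphism from $(c,m_2,m_3,\dots)$ to the ordinary algebra $c$, whose linear term is the identity. It induces a filtered isomorphism of Hochschild complexes that is the identity on the associated graded spaces. On cohomology this is the required algebra isomorphism.
\end{proof}

\section{The Brauer homomorphism on Hochschild cohomology}\label{sec:brauer}

We identify $\HH^*(kG)$ with $H^*(G,kG)$, where $G$ acts by conjugation. For a class $x$ and $g\in G$, restricting to $C_G(g)$ and taking the coefficient of $g$ gives $x_g\in H^*(C_G(g),k)$. These components determine $x$.

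The algebra $\HH^*(kG)$ has a Batalin--Vilkovisky operator $\Delta$ of degree $-1$ (see~\cite{me,lz}). Up to sign, it acts on $x_g$ as the derivation of $H^*(C_G(g),k)$ obtained from the homomorphism $\mathbb{Z}\times C_G(g)\to C_G(g)$, $(n,h)\mapsto g^nh$. For $\xi$ of degree $1$ and $x$ of even degree, the Gerstenhaber bracket is
\begin{align}\label{eq:BV}
[\xi,x]=\pm\bigl(\Delta(\xi x)-\Delta(\xi)x+\xi\Delta(x)\bigr).
\end{align}
If $z$ is a central element, then $[\xi,z]=\xi(z)$.

Let $Q\leq G$ be elementary abelian and set $C:=C_G(Q)$. We use three maps.
\begin{itemize}
\item $\Br_Q:\HH^*(kG)\to\HH^*(kC)$ is restriction to $C$ followed by the projection $kG\to kC$. In degree $0$ it is the usual Brauer homomorphism.
\item $\beta_Q:\HH^*(kG)\to Z(kC)\otimes S(Q)$ is $\Br_Q$ followed by restriction to $Q$.
\item $\Tr:\HH^*(kC)\to\HH^*(kG)$ is the inclusion $kC\to kG$ followed by corestriction.
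\end{itemize}
On components, $\Br_Q$ and $\Tr$ are restrictions and corestrictions between $C_G(g)$ and $C_C(g)$, for $g\in C$. Both subgroups contain $g$, so both maps commute with $\Delta$.

We call $f\in H^{\mathrm{ev}}(C,k)$ \emph{$Q$-generic} if it is a $p^{\mathrm{th}}$ power and restricts to zero on every subgroup of $C$ that does not contain $Q$.

\begin{lem}\label{lem:brauer}$ $
\begin{enumerate}
\item $\Br_Q$ preserves products and brackets.
\item If $f$ is $Q$-generic, then $x\Tr(fa)=\Tr(f\Br_Q(x)a)$ for all $x\in\HH^*(kG)$ and $a\in\HH^*(kC)$.
\item If $f$ is $Q$-generic, $\xi\in\HH^1(kG)$, $\eta=\Br_Q(\xi)$ and $z\in Z(kC)$, then $[\xi,\Tr(fz)]=\Tr(f\eta(z))$.
\item There are a $Q$-generic $f$ and a point $\omega\in k\otimes Q$ such that $\beta_Q(\Tr(fy))$ takes the value $y$ at $\omega$, for all $y\in Z(kC)$.
\end{enumerate}
\end{lem}

\begin{proof}$ $
\begin{enumerate}
\item Write the restriction of $x$ to $C$ as $\Br_Q(x)+x'$, with $x'\in H^*(C,k[G\setminus C])$. Then $x'$ is a sum of corestrictions from subgroups $L\leq C$ not containing $Q$, and so is every multiple of $x'$. Given such an $L$, choose $u\in Q\setminus L$. As $u$ acts trivially on $kC$, restriction from $L\times\langle u\rangle$ to $L$ is surjective on cohomology with coefficients in $kC$. The corresponding corestriction is therefore zero. So every multiple of $x'$ projects to zero in $H^*(C,kC)$, and $\Br_Q$ is multiplicative. It commutes with $\Delta$ and hence preserves brackets.
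\item We have $fx'=0$, so this is the projection formula.
\item Derivations annihilate $p^{\mathrm{th}}$ powers, so $\Delta$ commutes with multiplication by $f$. Now apply part (2) to each term of (\ref{eq:BV}).
\item We use Quillen's stratification~\cite{qu}. As $Q$ is central in $C$, the space $k\otimes Q$ injects into the cohomological variety of $C$. Choose $\omega$ in no proper $\mathbb{F}_p$-rational subspace. Then $\omega$ is not in the image of the variety of any subgroup that does not contain $Q$. It also has trivial stabiliser in $N_G(Q)/C$. So some even class is $1$ at $\omega$, vanishes at the other $N_G(Q)$-conjugates of $\omega$ and is nilpotent on all those subgroups. Raising it to a large power of $p$ gives a $Q$-generic class $f$. In the Mackey formula for the restriction of $\Tr(fy)$ to $Q$, only elements of $N_G(Q)$ contribute. Hence
\begin{align*}
\beta_Q(\Tr(fy))=\sum_{g\in N_G(Q)/C}{}^gy\otimes{}^g(f|_Q),
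\end{align*}
and the claim follows.\qedhere
\end{enumerate}
\end{proof}

\section{Blocks with abelian defect groups}\label{sec:abelian}

In this section $c$ is a block of $kG$ with abelian defect group $D$ and inertial quotient $E$, taken with respect to a fixed maximal Brauer pair. Set $\Omega:=\Omega_1(D)$ and $S:=S(\Omega)$. Let $c_\Omega$ be the corresponding block of $kC_G(\Omega)$, and $e_\Omega$ its identity.

The $p'$-group $E$ acts faithfully on $\Omega$ and is identified with $N_G(\Omega,e_\Omega)/C_G(\Omega)$. The block $c_\Omega$ is nilpotent. So it is a matrix algebra over $kD$ as a $k\Omega$-algebra, and $\Br_D$ is an $E$-equivariant isomorphism $Z(c_\Omega)\cong kD$. Multiplying $\beta_\Omega$ by $e_\Omega$ gives a homomorphism of graded algebras
\begin{align*}
\beta:\HH^*(c)\to R:=(kD\otimes S)^E.
\end{align*}
We write $\hat S$ and $\hat R$ for the completions with respect to degree.

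\begin{lem}\label{lem:R}
The map $\beta$ is surjective. Its kernel consists of those $x$ for which $fx$ lies in the ideal generated by the odd elements, for some even non-nilpotent $f$. The same statements hold for $\cH(c)\to\hat R$.
\end{lem}

\begin{proof}
Let $C:=C_G(\Omega)$ and $a\in\HH^*(c_\Omega)$. We compute $\Br_\Omega(\Tr(a))$ by the Mackey formula. As in the proof of Lemma~\ref{lem:brauer}, the term indexed by $g$ vanishes unless $\Omega\leq{}^gC$. In that case it is a corestriction of $\Br_{\Omega\cdot{}^g\Omega}({}^ga)$. This is zero unless ${}^g\Omega=\Omega$, since $D$ has no larger elementary abelian subgroup. Hence $e_\Omega\Br_\Omega(\Tr(a))=\sum_{g\in E}{}^ga$, and $e_\Omega\Br_\Omega$ maps $\HH^*(c)$ onto $\HH^*(c_\Omega)^E$.

Suppose $x$ is in the kernel of this map. The $c$-Brauer pairs with first component $\Omega$ are conjugate, so $\Br_\Omega(x)=0$. The restriction of $x$ to $D$ is then a sum of corestrictions from subgroups of smaller rank. By~\cite{qu} there is a homogeneous $\delta\in H^{\mathrm{ev}}(G,k)$ that is zero on these subgroups and not nilpotent on $\Omega$. Restriction to $D$ is injective on $H^*(G,c)$, so $\delta x=0$.

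Next, $\HH^*(c_\Omega)\cong kD\otimes H^*(D,k)$ maps onto $kD\otimes S$, with kernel generated by the odd elements. Taking $E$-invariants shows that $\beta$ is surjective. For a large power $q$ of $p$, the $q^{\mathrm{th}}$ powers of the even elements of $\HH^*(c_\Omega)$ form a domain on which $E$ acts faithfully. After inverting its non-zero invariants, Galois descent shows that the kernel of $\HH^*(c_\Omega)^E\to R$ is generated by odd invariants.

So every element of $\ker(\beta)$ has the stated property. As $\ker(\beta)$ is finitely generated, a single $f$ serves for the whole ideal, and hence for its completion. The converse holds because the non-nilpotent elements of $kD\otimes\hat S$ are not zero divisors.
\end{proof}

In particular, $\hat R$ is determined by the $\mathbb{Z}/2$-graded algebra $\cH(c)$. We now show how much of $kD\otimes\hat S$ can be recovered from $\hat R$. Set $J:=J(kD)$ and $V:=J/J^2$. As the action is coprime, $V\cong k\otimes\Omega$ as $kE$-modules. Define
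\begin{align*}
L_i:=(J^i/J^{i+1}\otimes\hat S)^E.
\end{align*}
By Galois descent, $(J^i\otimes\hat S)^E$ consists of the elements of $\hat R$ that have a multiple, by a non-nilpotent element, in the $i^{\mathrm{th}}$ power of the nilradical. So the graded ring $\bigoplus_iL_i$ is determined by $\hat R$. Each $L_i$ is torsion-free over $L_0=\hat S^E$, and $\Sym^i(L_1)\to L_i$ has torsion cokernel.

\begin{lem}\label{lem:cover}
Let $c'$ be another block with abelian defect group, and mark the objects attached to it with a prime. Every $k$-algebra isomorphism $\hat R'\cong\hat R$ gives an isomorphism $\hat S'\cong\hat S$ extending $L_0'\cong L_0$, and a compatible isomorphism $V'\otimes\hat S'\cong V\otimes\hat S$ extending $L_1'\cong L_1$.
\end{lem}

\begin{proof}
Let $\mathfrak{q}$ be a height one prime of $L_0$ with local uniformiser $\pi$. Let $\mathfrak{Q}$ be a prime of $\hat S$ above it, with inertia group $I$ of order $e$. If $e=1$, then $L_1$ generates $V\otimes\hat S$ at $\mathfrak{Q}$ and every map $\Sym^i(L_1)\to L_i$ is surjective at $\mathfrak{q}$.

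Suppose $e>1$. Then $\mathfrak{Q}$ is generated by a linear form $\tau$, and $I$ is generated by a reflection. The non-trivial eigenvalue of this reflection is its determinant, so $e$ divides $p-1$. Choose a basis $X_1,\dots,X_r$ of $V$ such that $\tau X_1,X_2,\dots,X_r$ are $I$-invariant. For $i<p$ we have $J^i/J^{i+1}=\Sym^i(V)$. So, after strict henselisation at $\mathfrak{q}$, the module $L_i$ has as a basis the monomials
\begin{align*}
\tau^{\overline{a}_1}X_1^{a_1}\cdots X_r^{a_r},\qquad a_1+\dots+a_r=i,
\end{align*}
where $\overline{a}_1$ is the least non-negative residue of $a_1$ modulo $e$. This has two consequences.
\begin{enumerate}
\item[(a)] The number $e$ is the least $i$ for which $\Sym^i(L_1)\to L_i$ is not surjective at $\mathfrak{q}$.
\item[(b)] An element $y\in(L_1)_\mathfrak{q}$ satisfies $y^e\in\pi(L_e)_\mathfrak{q}$ if and only if its coefficients at $X_2,\dots,X_r$ are divisible by $\pi$. Hence $V\otimes\hat S_\mathfrak{Q}$ is generated by $L_1$ and the elements $\tau^{-1}y$, for such $y$.
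\end{enumerate}

Identify $L_0'$ with $L_0$, and embed $\hat S$ and $\hat S'$ in an algebraic closure of $\Frac(L_0)$. Both are tame Galois covers, and by (a) they have the same ramification index at every height one prime. By Abhyankar's lemma, their normalised compositum is unramified in codimension one over each of them. It is then \'etale over each, by purity of the branch locus. Both rings are complete and local with algebraically closed residue field, so $\hat S=\hat S'$.

Finally, $V\otimes\hat S$ and $V'\otimes\hat S'$ are free submodules of $L_1\otimes_{L_0}\Frac(\hat S)$. By (b) they agree at every height one prime, and so they are equal.
\end{proof}

The ring $R$ only sees the part of Hochschild cohomology with full support. The next lemma deals with the remaining derivations. The use of homogeneous central units in its proof is borrowed from Koshitani and K\"ulshammer~\cite{kk}.

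\begin{lem}\label{lem:small}
Let $Q\leq Z(G)$ be elementary abelian and $0\neq\eta\in\HH^1(c)$. Suppose $\Br_{Q'}(\eta)=0$ for every elementary abelian $Q'>Q$. Then $\eta(Z(c))\neq0$. If $Q\neq\Omega$, then also $\eta(\eta(Z(c)))=0$.
\end{lem}

\begin{proof}
Write $D=D_1\times D_2$, where $D_1:=[D,E]$ and $D_2:=C_D(E)$. Note that $Q\leq D_2$. Let $A$ be a source algebra of $c$, and identify $\HH^*(A)$ with $\HH^*(c)$. By Puig's theorem on hyperfocal subalgebras~\cite{pu00}, there is a $D$-stable unital subalgebra $A_1\supseteq kD_1$ with $A=\bigoplus_{d\in D_2}A_1d$.

This is a grading by an abelian group, so $Z(A)$ is graded. The Brauer homomorphism $Z(A)\to A(D)=kD$ respects the grading and has image $(kD)^E$. So each $d\in D_2$ is the image of a central element $z_d$ of degree $d$. It is a unit because $Z(A)$ is local. Thus
\begin{align*}
A=\bigoplus_{d\in D_2}A_1z_d.
\end{align*}
In particular, $A$ is a direct sum of copies of $A_1$ as an $A_1$-bimodule. By the Krull--Schmidt theorem, $A_1$ is a symmetric algebra.

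Suppose $g\in G$ is centralised by some $u\in D_1$ of order $p$. The hypothesis for $Q'=Q\times\langle u\rangle$ shows that $\eta_g$ vanishes on $C_{D_1}(g)$. Hence $\eta$ restricts to zero in $H^1(D_1,A)$. The multiplication map $A\otimes_{kD}A\to A$ is a split surjection of bimodules, and $A\otimes_{kD}A=A_1\otimes_{kD_1}A$. So the restriction map
\begin{align*}
\HH^1(A_1,A)=\Ext^1_{A_1\otimes A^{\mathrm{op}}}(A,A)\to\Ext^1_{kD_1\otimes A^{\mathrm{op}}}(A,A)=H^1(D_1,A)
\end{align*}
is injective. We may therefore represent $\eta$ by a derivation that vanishes on $A_1$. As $\eta\neq0$, some $\eta(z_d)$ is non-zero. This is the first claim.

Now assume $Q\neq\Omega$ and let $y\in\eta(Z(A))$. By part (1) of Lemma~\ref{lem:brauer}, $\Br_{Q'}(y)=0$ for every elementary abelian $Q'>Q$. If $D_1=1$, then $c$ is nilpotent and $\Br_D$ is injective on $Z(c)$, so $y=0$. We may thus assume $D_1\neq1$.

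No element in the support of $y$ in $kG$ is centralised by a non-trivial element of $D_1$, so $y\in\Tr_1^{D_1}(A)$. Multiplication by $y$ on $A$ therefore factors through a projective $kD_1$-$A$-bimodule. By the splitting above, it factors through a projective $A_1$-$A$-bimodule.

Write $y=\sum_dy_dz_d$ with $y_d\in Z(A_1)$. Each $y_d$ lies in the projective centre of the symmetric algebra $A_1$, and hence in its socle. Also $y_d\in\Tr_1^{D_1}(A)$, so $y_d$ is not a unit of $Z(A)$ and lies in $J(A_1)$. Consequently $y_dy'_{d'}=0$ for the coefficients of any two elements $y,y'\in\eta(Z(A))$. Taking $y'=\eta(z_d)$ gives $\eta(y)=\sum_dy_d\eta(z_d)=0$.
\end{proof}

\begin{prop}\label{prop:toral}
Let $\xi\in\HH^1(c)$. If $[\xi,-]$ is diagonalisable on $\HH^*(c)$ and has image in $\ker(\beta)$, then $\xi=0$.
\end{prop}

\begin{proof}
Suppose $\xi\neq0$. Choose an elementary abelian $Q$ of maximal order with $\Br_Q(\xi)\neq0$. Choose a block $c_Q$ of $kC_G(Q)$ in which $\Br_Q(\xi)$ has a non-zero component $\eta$. This is a $c$-Brauer pair, so after conjugating we may assume it is contained in the fixed maximal pair. Then $D$ is a defect group of $c_Q$.

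By Lemma~\ref{lem:small}, applied to $c_Q$, there is $z\in Z(c_Q)$ with $\eta(z)\neq0$. Let $f$ be as in part (4) of Lemma~\ref{lem:brauer} and set $x:=\Tr(fz)$. By parts (2), (3) and (4) of that lemma, $x\in\HH^*(c)$ and $\beta_Q([\xi,x])$ takes the value $\eta(z)$ at $\omega$.

If $Q=\Omega$, this contradicts $[\xi,x]\in\ker(\beta)$. If $Q\neq\Omega$, then $[\xi,x]\neq0$, while
\begin{align*}
[\xi,[\xi,x]]=\Tr(f\eta(\eta(z)))=0
\end{align*}
by Lemma~\ref{lem:small}. This contradicts diagonalisability.
\end{proof}

\section{Regradings and the main theorem}\label{sec:main}

\begin{prop}\label{prop:derived}
Let $c$ and $c'$ be periodically equivalent blocks of finite groups over $k$. Suppose either that both have abelian defect groups, or that $\Out(c)$ contains no non-trivial torus. Then $c$ and $c'$ are derived equivalent.
\end{prop}

\begin{proof}
We use the notation of \S\ref{sec:rigid}. Write $Y=\bigoplus_iY_i^{\oplus n_i}$, with the $Y_i$ indecomposable and pairwise non-isomorphic. Choose lifts $T_i$ of the $Y_i$ and set $T:=\bigoplus_iT_i^{\oplus n_i}$. The basic algebra of $c$ is then graded, with its vertex idempotents in degree $0$, and we may choose homogeneous arrows. All degrees are even, and each $T_i$ may be replaced by an even shift. So we may assume that the arrows in some spanning tree of the quiver have degree $0$.

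If all arrows have degree $0$, then $T$ is a tilting complex with endomorphism ring $c$, and we are done by Rickard's theorem~\cite{ri89}. Suppose not, and let $m>0$ be the greatest common divisor of the degrees of the arrows. Let $\xi$ be the derivation of $c$ that acts as $n/m$ in degree $n$.

An inner derivation that vanishes on the vertex idempotents acts on the arrows from $i$ to $j$, modulo the square of the radical, as a scalar $h_i-h_j$. If it is zero on a spanning tree, then all these scalars are zero. Some arrow has degree $n$ with $p\nmid n/m$, so $\xi\neq0$ in $\HH^1(c)$. The same argument for inner automorphisms shows that the grading gives a non-trivial torus in $\Out(c)$. This settles the second case.

Now assume both blocks have abelian defect groups. By Lemma~\ref{lem:R}, $\ker(\beta)$ is a sum of weight spaces, so $R$ is graded by weights. We claim that $R$ has weight $0$.

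By Lemmas~\ref{lem:HH} and~\ref{lem:R} we have an isomorphism $\hat R'\cong\hat R$, and $\Phi_\lambda$ acts on $\hat R$. On $\hat R'$ it is the restriction of the automorphism of $kD'\otimes\hat S'$ that fixes $kD'$ and multiplies linear forms by $\lambda^2$. Let $\mathfrak{m}$ be the maximal ideal of $\hat S$. By Lemma~\ref{lem:cover}, the actions of $\Phi_\lambda$ on $L_0$ and $L_1$ extend to $\hat S$ and $V\otimes\hat S$. These extensions act as the scalar $\lambda^{2n}$ on $\mathfrak{m}^n/\mathfrak{m}^{n+1}$ and on $V\otimes\mathfrak{m}^n/\mathfrak{m}^{n+1}$.

Let $x$ be a non-zero element of $L_0$ or $L_1$ of cohomological degree $2n$ and weight $w$. By Lemma~\ref{lem:HH}, the leading term of $\Phi_\lambda(x)$ is $\lambda^{2n+w}x$, for all $\lambda$. Hence $w=0$. Each $L_i$ is torsion-free over $L_0$ and is generated up to torsion by products of elements of $L_1$. So only the weight $0$ occurs in any $L_i$, and the claim follows.

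Up to sign, $[\xi,-]$ acts as $w/m$ on the part of $\HH^*(c)$ of weight $w$. It is therefore diagonalisable, and by the claim its image lies in $\ker(\beta)$. Proposition~\ref{prop:toral} gives $\xi=0$, a contradiction.
\end{proof}

\begin{thm}\label{thm:main}
Let $b$ and $b'$ be blocks of finite groups over $\cO$. A stable equivalence of Morita type between them induces a bijection between their conjugacy classes of Brauer elements of order $p$. Suppose $(u,c)$ corresponds to $(v,c')$.
\begin{enumerate}
\item There is a generator $T$ of $K^b(\mathrm{proj}\,c')$ with no self-extensions of odd degree such that $\bigoplus_n\Hom(T,T[2n])\cong c$ as $k$-algebras.
\item If $c$ and $c'$ have abelian defect groups, in particular if $b$ and $b'$ do, then $c$ and $c'$ are derived equivalent.
\item If $\Out(c)$ contains no non-trivial torus, then $c$ and $c'$ are derived equivalent, whatever their defect groups.
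\end{enumerate}
\end{thm}

\begin{proof}
Proposition~\ref{prop:periodic} gives the bijection and shows that $c$ and $c'$ are periodically equivalent. Part (1) now follows from Lemma~\ref{lem:lift}, and parts (2) and (3) from Proposition~\ref{prop:derived}.
\end{proof}

We finish with consequences for Picard groups and for Brou\'e's abelian defect group conjecture.

\begin{cor}
Let $b$ be a block over $\cO$ with abelian defect group.
\begin{enumerate}
\item $\Pic(b)$ acts on the conjugacy classes of Brauer elements of order $p$ of $b$. If $(u,c)$ and $(v,c')$ lie in the same orbit, then $c$ and $c'$ are derived equivalent.
\item Suppose there is a stable equivalence of Morita type between $b$ and its Brauer correspondent. Then, for every Brauer element $(u,c)$ of order $p$, the block $c$ is derived equivalent to a block with normal defect group.
\end{enumerate}
\end{cor}

\begin{proof}
The bijection in Proposition~\ref{prop:periodic} is compatible with tensor products of bimodules, which gives the action in part (1). For part (2), note that if a block has a normal abelian defect group $D$, then $D$ is also a normal defect group of each of its Brauer correspondents in centralisers. Both parts now follow from Theorem~\ref{thm:main}.
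\end{proof}

\end{document}
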